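\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\dH}{\dim_{\mathrm H}}
\newcommand{\dP}{\dim_{\mathrm P}}
\newcommand{\hw}{\hat\omega}
\DeclareMathOperator{\htt}{ht}

\begin{document}
\title[Uniform approximation on manifolds]{The Baker--Schmidt problem for uniform approximation on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\hw(x)$ be the uniform exponent of $x\in\R^n$ for approximation by one linear form. Let $\M\subset\R^n$ be a connected analytic manifold of dimension $m\ge2$ lying in no hyperplane. We prove that, for every $\tau\in[n,\infty]$, the totally irrational points of $\M$ with $\hw(x)=\tau$ form a set of Hausdorff dimension at least
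\[
m-2+\frac n\tau
\]
and of packing dimension at least $m-1$. In particular the spectrum of $\hw$ on $\M$ is $[n,\infty]$. Under a curvature condition we prove that both bounds are equalities, outside a bounded range of $\tau$. For spheres and all other positively curved analytic hypersurfaces in $\R^n$, $n\ge6$, equality holds for every $\tau\ge n+5$. The results hold for general approximating functions.
\end{abstract}

\maketitle

\section{Introduction}

The study of small values of an integer linear form starts from the following consequence of the box principle. We write $\|y\|$ for the distance from $y\in\R$ to $\Z$, and $|q|$ for the supremum norm of $q\in\Z^n$.

\begin{thm}[Dirichlet, 1842]\label{Dir}
For every $x\in\R^n$ and $t\ge1$ there is $q\in\Z^n$ with $0<|q|\le t$ and $\|q\cdot x\|\le t^{-n}$.
\end{thm}

Forgetting that a solution exists at each scale $t$, one obtains an asymptotic statement.

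\begin{cor}\label{asym}
For every $x\in\R^n$ there are infinitely many $q\in\Z^n$ with $\|q\cdot x\|\le|q|^{-n}$.
\end{cor}

Throughout, $\M$ is a connected real analytic submanifold of $\R^n$ of dimension $m$. We call it \emph{nondegenerate} if it lies in no affine hyperplane. Kleinbock and Margulis \cite{KM} showed that, at almost every point of a nondegenerate manifold, the exponent $n$ in Corollary~\ref{asym} cannot be replaced by any $\tau>n$. The generalised Baker--Schmidt problem, which originates in \cite{BS}, asks for the size of the exceptional set. Its expected Hausdorff dimension is $m-1+(n+1)/(\tau+1)$. This is a lower bound by Dickinson and Dodson \cite{DD}. Equality was proved by R.~C.~Baker \cite{Ba78} for planar curves, by Bernik \cite{Be} for Veronese curves, and by Hussain, Schleischitz and Simmons \cite{HSS} for curved hypersurfaces.

We consider the same problem for Theorem~\ref{Dir}. Given a non-increasing function $\psi:[1,\infty)\to(0,\infty)$, the set of \emph{$\psi$-Dirichlet} points is
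\[
D(\psi):=\Big\{x\in\R^n:\ \min_{q\in\Z^n,\ 0<|q|\le t}\|q\cdot x\|\le\psi(t)\ \text{ for all large }t\Big\}.
\]
The \emph{uniform exponent} $\hw(x)$ is the supremum of those $w$ for which $x\in D(t^{-w})$. Rational hyperplanes lie in every $D(\psi)$, so one restricts to \emph{totally irrational} points, that is, points on no rational hyperplane. Put
\[
S(\tau):=\{x\in\R^n:\ x\text{ is totally irrational and }\hw(x)\ge\tau\}.
\]
Khintchine \cite{Kh} discovered that for $n\ge2$ even $S(\infty)$ is non-empty. The following estimates are due to R.~C.~Baker \cite{Ba77,Ba92}; see also Rynne \cite{Ry}.

\begin{thm}[Baker, 1977 and 1992]\label{Baker}
For $n\ge2$ and $\tau>n$,
\[
n-2+\frac n\tau\le\dH S(\tau)\le n-2+\frac{2n+2}{\tau+1}.
\]
\end{thm}

For $n=2$, Bugeaud, Cheung and Chevallier \cite{BCC} proved that the lower bound is exact when $\tau\ge2+\sqrt2$. Das, Fishman, Simmons and Urba\'nski \cite{DFSU} treated all $\tau$ in the plane, and gave estimates in higher dimensions, by means of a variational principle for the whole space.

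On manifolds, Khintchine's construction was carried out in \cite{KMW}. Related existence results are in \cite{HKN}.

\begin{thm}[Kleinbock--Moshchevitin--Weiss, 2021]\label{KMW}
If $m\ge2$ and $\M$ lies in no rational hyperplane, then $\M\cap D(\psi)$ contains uncountably many totally irrational points, whatever the function $\psi$.
\end{thm}

This leaves open which values $\hw$ takes on $\M$, and how large its level sets are. We answer the first question for all nondegenerate manifolds with $m\ge2$, and the second under the following condition. Let $\sigma$ denote surface measure. We say that $\M$ is \emph{$k$-transversal} if each of its points has a bounded neighbourhood $U\subset\M$ and a constant $C$ such that
\begin{equation}\label{trans}
\sigma\big(U\cap\pi^{-1}(A)\big)\le C\,\mathrm{vol}_k(A)
\end{equation}
for every orthogonal projection $\pi$ onto a $k$-dimensional subspace and every Borel subset $A$ of that subspace.

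\begin{thm}\label{main}
Let $\M$ be nondegenerate of dimension $m\ge2$. Let $\psi$ be non-increasing, with
\[
\tau:=\liminf_{t\to\infty}\frac{-\log\psi(t)}{\log t}\in[n,\infty],
\]
and let $E(\psi)$ be the set of totally irrational $x\in D(\psi)$ with $\hw(x)=\tau$.
\begin{itemize}
\item[(i)] We have
\[
\dH\big(\M\cap E(\psi)\big)\ge m-2+\frac n\tau,\qquad\dP\big(\M\cap E(\psi)\big)\ge m-1.
\]
\item[(ii)] Suppose that $\M$ is $k$-transversal for some $3\le k\le n$ and that $\tau\ge n+\max\big\{5,\frac{n+2}{k-2}\big\}$. Then every set $X$ with $E(\psi)\subset X\subset S(\tau)$ satisfies
\[
\dH(\M\cap X)=m-2+\frac n\tau,\qquad\dP(\M\cap X)=m-1.
\]
\end{itemize}
\end{thm}

By (i), the values of $\hw$ at the totally irrational points of $\M$ fill $[n,\infty]$. In (ii) one may take for $X$ the totally irrational points with $\hw=\tau$, or those of $D(\psi)$. Thus only the lower order of $1/\psi$ affects the dimension, although $D(\psi)$ imposes a condition at every large scale. Transversality follows from curvature (Lemma~\ref{curv}), which gives the following.

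\begin{cor}\label{hyp}
Let $\M$ be a connected analytic hypersurface in $\R^n$. Suppose that either $n\ge6$ and the second fundamental form is everywhere definite, or $n\ge12$ and the Gaussian curvature vanishes nowhere. Then, for every $\tau\in[n+5,\infty]$, the totally irrational $x\in\M$ with $\hw(x)=\tau$ form a set of Hausdorff dimension $n-3+n/\tau$ and packing dimension $n-2$.
\end{cor}

For the upper bound we use several best approximations at once. The difficulty is that long runs of consecutive best approximations can be linearly dependent, as Moshchevitin showed (see \cite{Mo}). An independent subfamily then skips long ranges of heights. Proposition~\ref{count} shows that the short vectors which were skipped make such subfamilies rare enough.

Section 2 collects the tools. Section 3 proves the upper bounds in Theorem~\ref{main}, and Section 4 the lower bounds. Section 5 discusses the hypotheses and the cases which remain open.

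\noindent\textbf{Notation:} We write $a\ll b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\ll b\ll a$. An affine function $P(x)=p+q\cdot x$ has height $\htt P=\max\{|p|,|q|\}$, and it is \emph{integral} if $(p,q)\in\Z^{n+1}$.

\section{Preliminaries and auxiliary results}

\subsection{Best approximations}

Let $x$ be totally irrational. There are integers $1=H_1<H_2<\cdots$ and vectors $q_i\in\Z^n$ with $|q_i|=H_i$ such that $\|q_i\cdot x\|$ decreases strictly with $i$ and
\[
\|q_i\cdot x\|=\min_{0<|q|<H_{i+1}}\|q\cdot x\|.
\]
Let $P_i(y)=p_i+q_i\cdot y$ be the integral affine function with $|P_i(x)|=\|q_i\cdot x\|$. The determinant arguments in the next lemma are classical and go back to Jarn\'ik; see \cite{Mo}.

\begin{lem}\label{best}
Let $\hw(x)>w>1$. There are an index $J$ and a rational subspace $W\subset\R^n$ of dimension $r\ge2$ with the following properties.
\begin{itemize}
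\item[(a)] For $i\ge J$ we have $\|q_i\cdot x\|\le H_{i+1}^{-w}$, the vectors $q_i,q_{i+1}$ are linearly independent, and $q_i,q_{i+1},\dots$ span $W$.
\item[(b)] If $r\ge3$, then $q_{i-2},q_{i-1},q_i$ are linearly independent for infinitely many $i$.
\item[(c)] If $r=2$, then $H_{i-1}^{w-1}\le6H_i$ for infinitely many $i$.
\end{itemize}
\end{lem}

\begin{proof}
The inequality in (a) follows by letting $t$ increase to $H_{i+1}$. Suppose that $bq_{i+1}=aq_i$ with $a,b$ coprime, so that $|b|<|a|\le H_{i+1}$. Then $bP_{i+1}-aP_i$ is an integer constant of modulus at most $2H_{i+1}^{1-w}$, so it vanishes for large $i$. This contradicts $|P_{i+1}(x)|<|P_i(x)|$. The spans of the tails of $(q_i)$ decrease, hence stabilise, and (a) follows. If the conclusion of (b) fails, the plane spanned by $q_{i-1},q_i$ is eventually constant, and so $r=2$.

Let $r=2$, and choose two coordinates $q',q''$ which determine $q\in W$. On $W$, the function $q\mapsto q\cdot x$ is a linear combination of $q'$ and $q''$. Hence
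\[
\Delta_i:=\det(p_j,q_j',q_j'')_{i-2\le j\le i}=\det\big(P_j(x),q_j',q_j''\big)_{i-2\le j\le i}
\]
is an integer of modulus at most $6H_{i-1}^{1-w}H_i$. Suppose that $\Delta_i=0$ for all large $i$. Then $p_i$ is eventually a fixed linear function of $q_i$, so $P_i(x)=\alpha q_i'+\beta q_i''$ with fixed $\alpha,\beta$ and, say, $\beta\ne0$. But then
\[
|\beta|\le|q_{i-1}'P_i(x)-q_i'P_{i-1}(x)|\le2H_i^{1-w}\to0,
\]
which is impossible. This proves (c).
\end{proof}

\subsection{Transversal manifolds}

\begin{lem}\label{curv}
\begin{itemize}
\item[(a)] A hypersurface with everywhere definite second fundamental form is $(n-2)$-transversal.
\item[(b)] If the second fundamental form of $\M$ has rank at least $2k+1$ at every point and in every normal direction, then $\M$ is $k$-transversal.
\end{itemize}
\end{lem}

\begin{proof}
(a) Near a given point write $\M=\{g=0\}$, where $\nabla g\ne0$ and the Hessian of $g$ is positive definite on the tangent space. Replacing $g$ by $g+\lambda g^2$ with $\lambda$ large, we may assume that the Hessian is at least $cI$, with $c>0$, on a small closed ball $B$ about the point. Let $\Pi$ be an affine $2$-plane meeting $B$. Use polar coordinates on $\Pi$ about the minimum point of $g$ on $B\cap\Pi$. Along each ray in $B\cap\Pi$ we have $\partial g/\partial\rho\ge c\rho$, so the integral of $\rho\,d\rho$ over $\{|g|\le\delta\}$ is at most $2\delta/c$. Thus $B\cap\Pi\cap\{|g|\le\delta\}$ has area $\ll\delta$. By Fubini's theorem,
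\[
\mathrm{vol}_n\big(B\cap\{|g|\le\delta\}\cap\pi^{-1}(A)\big)\ll\delta\,\mathrm{vol}_{n-2}(A).
\]
Dividing by $\delta$ and letting $\delta\to0$ gives \eqref{trans} for open $A$, and hence for Borel $A$.

(b) Let $\chi\ge0$ be a smooth cut-off of small support, equal to $1$ near the given point. At each point of $\M$, the phase $x\mapsto\xi\cdot x/|\xi|$ either has non-zero gradient or has Hessian of rank at least $2k+1$. Stationary phase \cite[Chapter VIII]{St} gives $|\widehat{\chi\sigma}(\xi)|\ll(1+|\xi|)^{-k-1/2}$. This bound is integrable over $k$-dimensional subspaces, uniformly in the subspace. By Fourier inversion the projections of $\chi\sigma$ have uniformly bounded densities.
\end{proof}

Corollary~\ref{hyp} follows from Theorem~\ref{main} with $k=n-2$ in the first case and $k=\lfloor n/2\rfloor-1$ in the second, since $5(k-2)\ge n+2$ in both.

\begin{lem}\label{strips}
Let $U$ satisfy \eqref{trans}, and let $e_1,\dots,e_\kappa\in\Z^n$ be linearly independent, where $\kappa\le k$. Then for all $L_1,\dots,L_\kappa>0$,
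\[
\sigma\{y\in U:\ \|e_j\cdot y\|\le L_j\ \text{ for }1\le j\le\kappa\}\ll L_1\cdots L_\kappa,
\]
with a constant depending only on $U$.
\end{lem}

\begin{proof}
Let $F$ be the set of all $y\in\R^n$ satisfying these inequalities. It is $\Z^n$-periodic. Its measure in $\R^n/\Z^n$ is at most $\prod_j2L_j$, because $y\mapsto(e_j\cdot y)_j$ is a surjective homomorphism of tori. Let $\pi$ be the projection onto a $k$-dimensional subspace containing the $e_j$, and let $U\subset B(0,R)$. Since $F$ is a union of fibres of $\pi$,
\[
\sigma(U\cap F)\ll\mathrm{vol}_k\big(\pi(F)\cap B(0,R)\big)\ll\mathrm{vol}_n\big(F\cap B(0,R+1)\big)\ll L_1\cdots L_\kappa.\qedhere
\]
\end{proof}

\subsection{Extremality}

\begin{thm}[Kleinbock--Margulis \cite{KM}]\label{KM}
Let $\Sigma\subset\R^N$ be a nondegenerate connected analytic manifold, and let $\eta>0$. For almost every $y\in\Sigma$ there is $c>0$ such that $\|q\cdot y\|\ge c|q|^{-N-\eta}$ for all non-zero $q\in\Z^N$.
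\end{thm}

\subsection{Dimensions and the mass distribution principle}

We refer to \cite[Chapter 2]{Fa} for Hausdorff dimension $\dH$ and packing dimension $\dP$. Both are countably stable, and $\dP$ is at most the upper box dimension. Our lower bounds come from the next statement, which is contained in \cite[Proposition 2.3]{Fa}.

\begin{pro}\label{mdp}
Let $\mu$ be a non-zero finite measure on a compact set $\mathcal E\subset\R^m$. If
\[
\liminf_{\rho\to0}\frac{\log\mu(B(u,\rho))}{\log\rho}\ge s\quad\text{for all }u\in\mathcal E,
\]
then $\dH\mathcal E\ge s$. If this holds with $\limsup$ in place of $\liminf$, then $\dP\mathcal E\ge s$.
\end{pro}

\section{Proof of Theorem \ref{main}: the upper bound}

Assume the hypotheses of part (ii). Fix $s\in(n/\tau,1)$, and choose $w<\tau$ so that
\begin{equation}\label{par}
ws>n,\qquad w\ge n+5-s,\qquad(k-2)(w-n)\ge n+2-s.
\end{equation}
Fix a neighbourhood $U$ as in \eqref{trans}, a compact subset $K$ of its interior, and a rational subspace $W$ of dimension $r\ge2$. Let $Z$ be the set of $x\in K\cap S(\tau)$ for which Lemma~\ref{best} produces $W$. By countable stability it is enough to prove that
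\[
\dH Z\le m-2+s,\qquad\dP Z\le m-1.
\]
Put $\kappa=\min\{k,r\}$.

For $X\subset K$ and $\delta\le1$, let $X^\delta$ be the $\delta$-neighbourhood of $X$ in $U$. A maximal $2\delta$-separated subset of $X$ shows that
\begin{equation}\label{cover}
X\text{ is covered by }\ll\delta^{-m}\sigma(X^\delta)\text{ balls of radius }2\delta.
\end{equation}

\subsection{Counting chains}

Let $G=(G_1,\dots,G_\kappa)$, where $G_1\ge\dots\ge G_\kappa\ge1$ are powers of $2$. A rational subspace $V\subset W$ of dimension $j\le\kappa$ is \emph{$G$-small} if, for each $1\le l\le j$, it contains $j-l+1$ linearly independent integer vectors of norm at most $G_l$.

A \emph{$G$-chain} is a linearly independent tuple $(e_1,\dots,e_\kappa)$ in $W\cap\Z^n$ such that $|e_1|\le2G_1$ and, for $2\le j\le\kappa$,
\[
|e_j|\le G_{j-1}\quad\text{and}\quad\mathrm{span}(e_1,\dots,e_j)\text{ is $G$-small}.
\]
The chain is \emph{short} if moreover $|e_2|\le G_2$.

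\begin{pro}\label{count}
The number of $G$-chains is
\[
\ll N(G):=G_1^{r+2}\,(G_2\cdots G_{\kappa-1})^{r+1}\,G_\kappa^{r-\kappa}.
\]
The number of short $G$-chains is $\ll(G_2/G_1)^2N(G)$.
\end{pro}

\begin{proof}
For a rational subspace $V\subset W$ of dimension $j$, let $n_V(t)$ be the number of integer points of $V$ of norm at most $t$. Covering a ball of radius $t'$ in $V$ by balls of radius $t/2$ and taking differences, we find that
\begin{equation}\label{doub}
n_V(t')\ll(t'/t)^j\,n_V(t)\qquad(t'\ge t).
\end{equation}
Let $\beta(V)$ be the number of linearly independent tuples $(f_1,\dots,f_j)$ in $V\cap\Z^n$ with $|f_l|\le2G_l$. We claim that
\begin{equation}\label{beta}
\beta(V)\ge2^{-j}\,n_V(G_1)\cdots n_V(G_j)\quad\text{if $V$ is $G$-small}.
\end{equation}
To see this, choose $f_j,f_{j-1},\dots,f_1$ in turn. When $f_l$ is to be chosen, the earlier choices span a space $V'$ of dimension $j-l$. So there is an integer vector $v\in V\setminus V'$ with $|v|\le G_l$. For each $f$ counted by $n_V(G_l)$, one of $f$ and $f+v$ lies outside $V'$. This gives at least $n_V(G_l)/2$ choices for $f_l$, and proves \eqref{beta}.

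Let $\nu(V)$ be the number of tuples $(e_1,\dots,e_j)$ which span $V$ and satisfy the conditions for a $G$-chain up to the index $j$. We show by induction on $j$ that
\begin{equation}\label{nu}
\nu(V)\ll A_j\,\beta(V),\qquad A_j:=\prod_{l=2}^j\Big(\frac{G_{l-1}}{G_l}\Big)^l.
\end{equation}
For $j=1$ we have $\nu=\beta$. Let $j\ge2$. We may assume that $V$ is $G$-small, since otherwise $\nu(V)=0$. Summing over the rational hyperplanes $V'$ of $V$, we get
\[
\nu(V)\le n_V(G_{j-1})\sum_{V'}\nu(V')\ll A_{j-1}\,n_V(G_{j-1})\sum_{V'}\beta(V')\le A_{j-1}\,n_V(G_{j-1})\prod_{l=1}^{j-1}n_V(2G_l).
\]
By \eqref{doub} the right side is $\ll A_j\,n_V(G_1)\cdots n_V(G_j)$. Now \eqref{beta} gives \eqref{nu}.

A linearly independent tuple determines its span. Hence the sum of $\beta(V)$ over all $V\subset W$ of dimension $\kappa$ is $\ll(G_1\cdots G_\kappa)^r$. Since $A_\kappa(G_1\cdots G_\kappa)^r=N(G)$, the first assertion follows. For short chains, $n_V(G_2)$ replaces $n_V(G_1)$ as the number of choices of $e_2$, and the factor $(G_1/G_2)^2$ disappears from $A_j$.
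\end{proof}

\subsection{Chains of best approximations}\label{chains}

Let $x\in Z$, and let $i$ be so large that $q_J,\dots,q_i$ span $W$. For $1\le j\le\kappa$, let $c_j$ be the least index $c\ge J$ such that $q_c,\dots,q_i$ span a space of dimension $j$, and call this space $V_j$. Then $i=c_1>c_2>\dots>c_\kappa\ge J$. Let $G_j$ be the power of $2$ with $G_j/2<H_{c_j}\le G_j$, and put
\[
e_1=q_i,\qquad e_j=q_{c_{j-1}-1}\quad(2\le j\le\kappa).
\]
The vectors $e_1,\dots,e_j$ form a basis of $V_j$. For $l\le j$, the $j-l+1$ vectors $q_{c_l},e_{l+1},\dots,e_j$ lie in $V_j$ and have norm at most $G_l$. They are linearly independent because $0\ne q_{c_l}\in V_l$. Therefore $(e_1,\dots,e_\kappa)$ is a $G$-chain with $|e_1|\le G_1$. By Lemma~\ref{best}(a),
\begin{equation}\label{vals}
\|e_1\cdot x\|\le(2/G_1)^w,\qquad\|e_j\cdot x\|\le(2/G_{j-1})^w\quad(2\le j\le\kappa).
\end{equation}
If $q_{i-2},q_{i-1},q_i$ are linearly independent, then $c_2=i-1$ and the chain is short.

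\subsection{Hausdorff dimension}

Let $X_G$ be the set of $x\in K$ satisfying \eqref{vals} for some short $G$-chain with $|e_1|\le G_1$. Put $\delta=G_1^{-w}G_2^{-1}$. Let $y\in X_G^\delta$, and take the chain of a point of $X_G$ within distance $\delta$ of $y$. All of $e_2,\dots,e_\kappa$ have norm at most $G_2$. Hence, for every integer $0\le a\le G_1/G_2$,
\[
\|(e_1+ae_2)\cdot y\|\ll G_1^{1-w}G_2^{-1},\qquad\|e_j\cdot y\|\ll G_{j-1}^{-w}\quad(2\le j\le\kappa).
\]
Each tuple $(e_1+ae_2,e_2,\dots,e_\kappa)$ is a short $G$-chain. So $y$ satisfies these inequalities for at least $G_1/G_2$ different short chains. Lemma~\ref{strips} and Proposition~\ref{count} give
\[
\sigma(X_G^\delta)\ll\frac{G_2}{G_1}\cdot\Big(\frac{G_2}{G_1}\Big)^2N(G)\cdot\frac{G_1^{1-w}}{G_2}\,(G_1\cdots G_{\kappa-1})^{-w}.
\]
By \eqref{cover}, $X_G$ has a cover by balls of radius $2\delta$ for which the sum of the $(m-2+s)$-th powers of the radii is
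\begin{equation}\label{cost}
\ll G_1^{r-ws}\,\Theta,\qquad\Theta:=G_2^{4-s}\,(G_2\cdots G_{\kappa-1})^{r+1-w}\,G_\kappa^{r-\kappa}.
\end{equation}

\noindent\textbf{Case I.} Let $r\ge3$, so that $\kappa\ge3$. By Lemma~\ref{best}(b), each $x\in Z$ lies in infinitely many $X_G$. By \eqref{par}, the exponents of $G_2,\dots,G_{\kappa-1}$ in $\Theta$ are non-positive. If $\kappa=r$, this gives $\Theta\le1$. Otherwise $\kappa=k$, and replacing each $G_j$ by $G_k$ gives
\[
\Theta\le G_k^{(k-2)(r-w)+r+2-s}\le1,
\]
again by \eqref{par}.

\noindent\textbf{Case II.} Let $r=2$. Take the pairs $(e_1,e_2)=(q_i,q_{i-1})$ given by Lemma~\ref{best}(c), and let $G_1,G_2$ be the least powers of $2$ bounding their norms. These are short chains. So each $x\in Z$ lies in infinitely many $X_G$ with $G_2^{w-1}\ll G_1$, and we use only such $G$. Since $w\ge5$, we have $\Theta\le G_2^4\ll G_1$.

Recall that $n\ge3$. In both cases, therefore, \eqref{cost} is $\ll G_1^{n-ws}$. For a given $G_1$ there are $\ll(\log2G_1)^\kappa$ tuples $G$, and $ws>n$, so the sum over $G$ converges. The Hausdorff--Cantelli lemma gives $\dH Z\le m-2+s$.

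\subsection{Packing dimension}

For an integer $T$, let $Z_T$ be the set of $x\in Z$ such that $q_J,\dots,q_{J'}$ span $W$ for some $J'$ with $H_{J'}\le T$. The sets $Z_T$ cover $Z$.

Let $\delta<T^{-w-1}$ and $x\in Z_T$. Take the largest $i$ with $H_i^{-w}\ge\delta H_{i-1}$. Then $i\ge J'$, so we may form the chain of \S\ref{chains}. It has $G_1\le2/\delta$. The choice of $i$ gives
\[
\|e_1\cdot x\|\le H_{i+1}^{-w}<\delta G_1,\qquad\delta|e_j|\le\delta H_{i-1}\le(2/G_{j-1})^w\quad(j\ge2).
\]
Thus every $y$ within distance $\delta$ of $x$ satisfies $\|e_1\cdot y\|\ll\delta G_1$ and $\|e_j\cdot y\|\ll G_{j-1}^{-w}$ for $j\ge2$. By Lemma~\ref{strips} and Proposition~\ref{count},
\[
\sigma(Z_T^\delta)\ll\delta\sum_{G:\ G_1\le2/\delta}G_1^{r+3-w}\,(G_2\cdots G_{\kappa-1})^{r+1-w}\,G_\kappa^{r-\kappa}.
\]
The exponents of $G_1,\dots,G_{\kappa-1}$ are non-positive. The last exponent vanishes if $\kappa=r$. If $\kappa=k$, the exponents add up to $(k-1)(r-w)+r+1\le0$. So every term is at most $1$.

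By \eqref{cover}, $Z_T$ is covered by $\ll\delta^{1-m}(\log(4/\delta))^\kappa$ balls of radius $2\delta$. Its upper box dimension is thus at most $m-1$, and $\dP Z\le m-1$.

Letting $s$ decrease to $n/\tau$, we see that part (ii) of Theorem~\ref{main} follows from part (i).

\section{Proof of Theorem \ref{main}: the lower bound}

As in \cite{Kh,KMW}, we pass from one rational hyperplane section of $\M$ to another. To obtain many continuations we use extremality on each section, in the way Dickinson and Dodson \cite{DD} use it on the whole manifold. Extremality will also exclude unwanted approximations.

\subsection{Hyperplane sections}

We need a local form of the classical fact that a general hyperplane section of a nondegenerate variety is nondegenerate.

\begin{lem}\label{sect}
There are a point $z\in\M$, a neighbourhood $O\subset\M$ of $z$, and an affine function $\ell_1$, with the following properties. The restriction of $\ell_1$ to $\M$ vanishes at $z$ and has non-zero differential there. For every affine function $\ell$ close to $\ell_1$, the set $O\cap\{\ell=0\}$ is a connected analytic manifold of dimension $m-1$ whose affine hull is $\{\ell=0\}$.
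\end{lem}

\begin{proof}
Consider the connected open pieces $\Sigma$ of sections $\M\cap\{\ell=0\}$ on which $\ell|_\M$ has non-zero differential. Choose $\Sigma$, with its function $\ell_1$, so that it contains the largest possible number $j$ of affinely independent points. Clearly $j\le n$.

By analyticity, shrinking $\Sigma$ does not change its affine hull. So we may assume that $\Sigma=O\cap\{\ell_1=0\}$, where $O$ is a small cube in a chart centred at a point $z\in\Sigma$ and having $\ell_1$ as first coordinate. For $\ell$ close to $\ell_1$, the section $\Sigma_\ell=O\cap\{\ell=0\}$ is an analytic graph over $\Sigma$, and it still contains $j$ affinely independent points. It remains to prove that $j=n$.

Suppose that $j<n$, and take affinely independent points $z_1,\dots,z_j\in\Sigma$. Consider the following $j+2\le n+1$ functionals on the space of affine functions: the evaluations at $z_1,\dots,z_j$, and the derivatives along two independent vectors tangent to $\M$ at $z_j$. The three functionals attached to $z_j$ are linearly independent. No non-zero affine function vanishes on an open subset of $\M$. Hence, by moving $z_1,\dots,z_{j-1}$ slightly in $\M$, one at a time, we can make all $j+2$ functionals independent.

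The new points lie on $\Sigma_\ell$ for some $\ell$ close to $\ell_1$. By the maximality of $j$, they span the affine hull of $\Sigma_\ell$. So an affine function vanishing at them vanishes on $\Sigma_\ell$, and its differential along $\M$ at $z_j$ is a multiple of that of $\ell$. But its two tangential derivatives can be prescribed freely. This is a contradiction.
\end{proof}

Since $m\ge2$, there is an affine function $\ell_2$ close to $\ell_1$, vanishing at $z$, whose differential along $\M$ at $z$ is independent of that of $\ell_1$. Choose an analytic parametrisation $\Phi:\Omega\to O$ of a neighbourhood of $z$, where $\Omega\subset\R^m$ is a small ball about $0$, such that
\[
\ell_1(\Phi(u))=u_1,\qquad\ell_2(\Phi(u))=u_2.
\]
For $a=1,2$ let $\mathcal N_a=\{\ell:\htt(\ell-\ell_a)<\epsilon_0\}$. Here $\epsilon_0<1$ is so small that every $\ell\in\mathcal N_a$ satisfies the conclusion of Lemma~\ref{sect}, and
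\begin{equation}\label{grad}
|\nabla(\ell\circ\Phi-u_a)|\le1/10\quad\text{on }\Omega.
\end{equation}
Lengths in $\R^m$ are Euclidean. Shrinking $\Omega$, we may assume that $\Phi$ is bi-Lipschitz and that $|u_1|,|u_2|<\epsilon_0/2$ on $\Omega$. Put $A=1+\max_a\htt\ell_a$.

\subsection{Cantor subset construction}

If $\tau<\infty$, fix $s$ with $m-2\le s<m-2+n/\tau$. If $\tau=\infty$, put $s=m-2$. Fix a sequence $\eta_g\to0$ in $(0,1/4)$ which, when $\tau<\infty$, satisfies
\begin{equation}\label{eta}
(s-m+2)(1+\eta_g)(\tau+\eta_g)<n.
\end{equation}

A \emph{node of type $a\in\{1,2\}$} consists of a closed ball $B\subset\Omega$, an integral affine function $P$ and a number $h_P>0$, such that $P/h_P\in\mathcal N_a$ and $P\circ\Phi$ vanishes at the centre of $B$. Rational affine functions are dense, so there is a node of type $1$ whose ball $B_0$ has its double inside $\Omega$. This is generation $0$.

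Let $(B,P,h_P)$ be a node of type $a$ in generation $g$, and let $B$ have radius $\varrho$. Put $b=3-a$ and $\eta=\eta_g$. We construct its children, which have type $b$. They depend on a parameter $Y$, to be taken large in terms of the node. Set
\[
h=Y^{1+\eta},\qquad T=Ah,\qquad d=\frac{\psi(T)}{5h_P}.
\]
If $\tau<\infty$ we restrict to those $Y$ for which
\begin{equation}\label{order}
\psi(T)\ge T^{-\tau-\eta}.
\end{equation}
There are arbitrarily large such $Y$. In all cases $\psi(T)$ and $d$ are $o(Y^{-n})$, because $\tau\ge n$.

\noindent\textbf{Step I.} \emph{Marked points.} By \eqref{grad}, the set $\Sigma=\{P\circ\Phi=0\}$ is a Lipschitz graph of small slope through the centre of $B$. Parametrise the rational hyperplane $\{P=0\}$ by $n-1$ of the coordinates. An integral affine function $R\notin\Q P$ restricts to a non-zero affine function of these coordinates. Its coefficients are $O_P(\htt R)$ and have a common denominator depending only on $P$.

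Lemma~\ref{sect} and Theorem~\ref{KM} therefore give a constant $c>0$, and a subset of $\Sigma\cap\frac12B$ having at least half of its $(m-1)$-dimensional measure, such that
\begin{equation}\label{dio}
|R(x)|\ge c\,(\htt R)^{1-n-\eta}\quad\text{for all integral }R\notin\Q P
\end{equation}
whenever $x=\Phi(v)$ with $v$ in this subset. Choose a maximal $20Y^{-n}$-separated set of such $v$, and call its elements \emph{marked points}. There are $\gg(\varrho Y^n)^{m-1}$ of them, and a ball of radius $\rho\ge Y^{-n}$ contains $\ll(\rho Y^n)^{m-1}$ of them. These two constants depend only on $m$.

\noindent\textbf{Step II.} \emph{New hyperplanes.} Let $v$ be a marked point and $x=\Phi(v)$. In the space $\R^{n+1}$ of affine functions, the convex body
\[
\mathcal C=\{\phi:\ \htt\phi\le Y,\ |\phi(x)|\le Y^{1-n}\}
\]
has volume $\asymp Y$. Let $\lambda_1\le\dots\le\lambda_{n+1}$ be its successive minima. Clearly $\lambda_1\ge1/Y$. The body $\lambda_2\mathcal C$ contains an integral $R\notin\Q P$, so \eqref{dio} gives $\lambda_2^{n+\eta}\ge cY^{-\eta}$, whence $\lambda_2\gg_cY^{-\eta/n}$. By Minkowski's second theorem,
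\[
\lambda_{n+1}\ll_cY^{\eta(n-1)/n}=o(Y^\eta).
\]
Every translate of $(n+1)\lambda_{n+1}\mathcal C$ contains an integer point. Take the translate centred at $h(\ell_b-\ell_b(x))$. For large $Y$ we obtain an integral affine function $R_v$ with
\begin{equation}\label{Rv}
R_v/h\in\mathcal N_b,\qquad|R_v(x)|/h\le Y^{-n},\qquad\htt R_v\le T.
\end{equation}

\noindent\textbf{Step III.} \emph{Children.} Let $\Psi_v(u)$ be obtained from $u\in\Omega$ by replacing the coordinate $u_a$ by $P(\Phi(u))/h_P$ and the coordinate $u_b$ by $R_v(\Phi(u))/h$. By \eqref{grad}, $\Psi_v$ differs from the identity by a $\frac15$-Lipschitz map. So it distorts distances by a factor in $[\frac45,\frac65]$, and the image of $B(v,4Y^{-n})$ contains the closed ball of radius $3Y^{-n}$ about $\Psi_v(v)$.

Consider the points $u'\in\R^m$ with
\[
u'_a=3d,\qquad u'_b=0,\qquad(u'_j-v_j)_{3\le j\le m}\in6d\,\Z^{m-2}\cap B(0,Y^{-n}).
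\]
For $m=2$ there is exactly one. By \eqref{Rv}, these points lie within $3Y^{-n}$ of $\Psi_v(v)$. The closed balls of radius $d$ about their preimages under $\Psi_v$, each taken with $R_v$ and $h$, are nodes of type $b$. We call them the \emph{cluster} of $v$. The children of our node are the members of all the clusters. By \eqref{grad}, at every point $u$ of a child,
\begin{equation}\label{Pval}
\psi(T)/5\le P(\Phi(u))\le\psi(T).
\end{equation}

All children lie in $B$ when $Y$ is large. Let $\mathcal E$ be the intersection, over all generations, of the union of the balls of that generation. It is a non-empty compact set. We choose the parameters so that $Y$ and $T$ increase to infinity along every branch.

\begin{lem}\label{incl}
We have $\Phi(\mathcal E)\subset E(\psi)$.
\end{lem}

\begin{proof}
Let $y=\Phi(u)$ with $u\in\mathcal E$, and follow the branch of nodes containing $u$. Consider a node $(B,P,h_P)$ with parameter $T$, whose parent has parameter $T_-$. Then $\htt P\le T_-$ by \eqref{Rv}, and $|P(y)|\le\psi(T)\le\psi(t)$ for $T_-\le t\le T$ by \eqref{Pval}. Hence $y\in D(\psi)$, and so $\hw(y)\ge\tau$.

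For the opposite inequality, let $u$ lie in the cluster of $v$. Then $y$ is within $O(Y^{-n})$ of $x=\Phi(v)$. Let $0<|q|\le Y^{1-\eta}$, and let $R$ be the integral affine function with linear part $q$ and $|R(y)|=\|q\cdot y\|$. We have $\htt R\ll Y^{1-\eta}$, so $(\htt R)^{n+\eta}=o(Y^n)$.

If $R\notin\Q P$, then for large $Y$, by \eqref{dio},
\[
|R(y)|\ge c\,(\htt R)^{1-n-\eta}-O(Y^{-n}\htt R)\ge\tfrac c2(\htt R)^{1-n-\eta}\ge Y^{-n}\ge\psi(T).
\]
If $R=\lambda P$ with $\lambda\in\Q$, then $|\lambda|\ge1/\htt P$, and \eqref{Pval} applies. In either case,
\[
\min_{0<|q|\le Y^{1-\eta}}\|q\cdot y\|\ge\frac{\psi(T)}{5\htt P}>0.
\]
Since $Y\to\infty$ along the branch, $y$ is totally irrational. Let $\tau<\infty$. For large $Y$ we have $Y^{1-\eta}\ge T^{1-3\eta}$, and by \eqref{order} the last minimum is at least $T^{-\tau-2\eta}$. As $\eta\to0$ along the branch, $\hw(y)\le\tau$.
\end{proof}

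\subsection{Gap estimation}

The cluster of $v$ lies in $B(v,5Y^{-n})$, so different clusters are at distance at least $10Y^{-n}$. Inside a cluster the centres are $5d$-separated, so the gaps between children are at least $3d$. Consequently, if a node has ball $B$ of radius $\varrho$, then
\begin{equation}\label{gap}
B(u,\rho)\cap\mathcal E\subset B\qquad\text{for all }u\in B\cap\mathcal E\text{ and }\rho<\varrho.
\end{equation}
All clusters of a node have the same number of members, which is $\asymp(dY^n)^{2-m}$. A ball of radius $\rho\ge d$ meets $\ll(\rho/d)^{m-2}$ members of any one cluster. These constants depend only on $m$.

\subsection{Mass distribution on $\mathcal E$}

Give $B_0$ a mass equal to the $s$-th power of its radius, and divide the mass of each node equally among its children. This defines a measure $\mu$ on $\mathcal E$. In the notation above, each cluster has mass
\begin{equation}\label{clus}
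\ll\mu(B)\,(\varrho Y^n)^{1-m}.
\end{equation}
So each child $B'$ has mass $\ll\mu(B)\varrho^{1-m}Y^{-n}d^{m-2}$.

We have $Y^{-n}d^{m-2-s}\to0$ as $Y\to\infty$. This is clear for $s=m-2$, and otherwise it follows from \eqref{eta} and \eqref{order}. We may therefore take $Y$ so large that
\begin{equation}\label{node}
\mu(B')\le d^s,
\end{equation}
and also so large that each cluster has mass at most $Y^{-n(m-1-\eta)}$.

\subsection{The H\"older exponent of the measure $\mu$}

Let $u\in\mathcal E$ and let $\rho$ be small. Choose the node containing $u$ for which $d\le\rho<\varrho$. By \eqref{gap}, only its children contribute to $\mu(B(u,\rho))$. By \eqref{node} for the previous generation, $\mu(B)\le\varrho^s$.

\noindent\textbf{Case I.} Let $\rho\ge Y^{-n}$. The ball meets $\ll(\rho Y^n)^{m-1}$ clusters. By \eqref{clus}, and since $s\le m-1$,
\[
\mu(B(u,\rho))\ll\varrho^s(\rho/\varrho)^{m-1}\le\rho^s.
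\]

\noindent\textbf{Case II.} Let $\rho<Y^{-n}$. The ball meets only one cluster. By \eqref{node}, and since $s\ge m-2$,
\[
\mu(B(u,\rho))\ll d^s(\rho/d)^{m-2}\le\rho^s.
\]

The constants in both cases depend only on $m$. Finally, for $\rho=Y^{-n}$ the ball meets only one cluster, so $\mu(B(u,\rho))\le\rho^{m-1-\eta}$.

\subsection{Conclusion}

Proposition~\ref{mdp} gives $\dH\mathcal E\ge s$ and $\dP\mathcal E\ge m-1$. The map $\Phi$ is bi-Lipschitz, and $s$ can be taken arbitrarily close to $m-2+n/\tau$. Together with Lemma~\ref{incl}, this proves part (i), and completes the proof of Theorem~\ref{main}.\qed

\section{Final remarks}

Part (i) of Theorem~\ref{main} does not extend to curves. On the Veronese curve, $\hw\le2n-1$ at every totally irrational point, by Davenport and Schmidt \cite{DS}.

Nondegeneracy alone is not enough in part (ii). Take a circle $\Gamma\subset\R^2$ through a totally irrational point $y$ with $\hw(y)=\infty$, and let $\M=\Gamma\times\R\subset\R^3$. All but countably many points of the line $\{y\}\times\R$ lie in $S(\infty)$. So $\dH(\M\cap S(\tau))\ge1>3/\tau$ for every $\tau>3$.

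Part (ii) is not confined to hypersurfaces. By Lemma~\ref{curv}(b) with $k=3$, it applies for $\tau\ge2n+2$ to any $\M$ whose second fundamental form has rank at least $7$ in every normal direction. Open subsets of $\R^n$ are $n$-transversal, so it also shows that the lower bound in Theorem~\ref{Baker} is exact for $n\ge3$ and $\tau\ge n+5$.

Some restriction on $\tau$ is needed in part (ii). For $\M=\R^n$, the dimension of $S(\tau)$ tends to $n^2/(n+1)$ as $\tau$ decreases to $n$ \cite{DFSU}, whereas $n-2+n/\tau$ tends to the smaller value $n-1$. We do not claim that the constant $5$ is optimal. For $n<\tau<n+5$, and for manifolds which are not $3$-transversal, such as surfaces, we obtain only the lower bounds of part (i).

\begin{thebibliography}{99}

\bibitem{BS} A. Baker and W. M. Schmidt, \emph{Diophantine approximation and Hausdorff dimension}, Proc. London Math. Soc. (3) \textbf{21} (1970), 1--11.

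\bibitem{Ba77} R. C. Baker, \emph{Singular $n$-tuples and Hausdorff dimension}, Math. Proc. Cambridge Philos. Soc. \textbf{81} (1977), 377--385.

\bibitem{Ba78} R. C. Baker, \emph{Dirichlet's theorem on Diophantine approximation}, Math. Proc. Cambridge Philos. Soc. \textbf{83} (1978), 37--59.

\bibitem{Ba92} R. C. Baker, \emph{Singular $n$-tuples and Hausdorff dimension. II}, Math. Proc. Cambridge Philos. Soc. \textbf{111} (1992), 577--584.

\bibitem{Be} V. I. Bernik, \emph{Application of the Hausdorff dimension in the theory of Diophantine approximations}, Acta Arith. \textbf{42} (1983), 219--253.

\bibitem{BCC} Y. Bugeaud, Y. Cheung and N. Chevallier, \emph{Hausdorff dimension and uniform exponents in dimension two}, Math. Proc. Cambridge Philos. Soc. \textbf{167} (2019), 249--284.

\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. \textbf{437} (2024), 109435.

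\bibitem{DS} H. Davenport and W. M. Schmidt, \emph{Approximation to real numbers by algebraic integers}, Acta Arith. \textbf{15} (1969), 393--416.

\bibitem{DD} H. Dickinson and M. M. Dodson, \emph{Extremal manifolds and Hausdorff dimension}, Duke Math. J. \textbf{101} (2000), 271--281.

\bibitem{Fa} K. Falconer, \emph{Techniques in fractal geometry}, Wiley, Chichester, 1997.

\bibitem{HKN} L. Hong, D. Kleinbock and V. Neckrasov, \emph{Uniform Diophantine approximation with restrictions via total density of collections of subspaces}, arXiv:2603.25988.

\bibitem{HSS} M. Hussain, J. Schleischitz and D. Simmons, \emph{The generalized Baker--Schmidt problem on hypersurfaces}, Int. Math. Res. Not. IMRN (2021), no.~12, 8845--8867.

\bibitem{Kh} A. Khintchine, \emph{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo \textbf{50} (1926), 170--195.

\bibitem{KM} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. (2) \textbf{148} (1998), 339--360.

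\bibitem{KMW} D. Kleinbock, N. Moshchevitin and B. Weiss, \emph{Singular vectors on manifolds and fractals}, Israel J. Math. \textbf{245} (2021), 589--613.

\bibitem{Mo} N. G. Moshchevitin, \emph{Khintchine's singular Diophantine systems and their applications}, Russian Math. Surveys \textbf{65} (2010), 433--511.

\bibitem{Ry} B. P. Rynne, \emph{A lower bound for the Hausdorff dimension of sets of singular $n$-tuples}, Math. Proc. Cambridge Philos. Soc. \textbf{107} (1990), 387--394.

\bibitem{St} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, Princeton, 1993.

\end{thebibliography}

\end{document}
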